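\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}\newcommand{\QQ}{\mathbb Q}
\newcommand{\mc}{\mathcal}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Stab}{\operatorname{Stab}}\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\gr}{\operatorname{gr}}\newcommand{\sg}{\operatorname{sg}}
\newcommand{\rk}{\operatorname{rk}}\newcommand{\add}{\operatorname{add}}
\newcommand{\Fil}{\mathsf F}
\newcommand{\pr}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{df}[theorem]{Definition}
\newtheorem{q}{Question}[section]
\newtheorem*{theorem2}{Theorem}
\numberwithin{equation}{section}

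\begin{document}
\title{A Nielsen--Thurston theorem for derived categories of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an autoequivalence of the derived category of a complex projective K3 surface is periodic, or reducible, or has categorical entropy at least $c$, where $c>0$ is an absolute constant. More precisely, below this threshold a bounded power is either a shifted product of twists in a single ADE configuration, or takes general points to points on a twisted Fourier--Mukai partner. The proof develops a categorical version of geodesic currents. The same method shows that every spherical object on a K3 surface is stable for some Bridgeland stability condition.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Dimitrov, Haiden, Katzarkov and Kontsevich \cite{DHKK} proposed to study groups of autoequivalences in the way one studies mapping class groups, with stability conditions in the role of Teichm\"uller space. They defined the entropy $h=h_0$ of a functor and asked what the set of entropies of a given category looks like. Their models were Thurston's theory \cite{FLP} and the gap in the dynamical spectrum of birational maps \cite{BC}.

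The basic fact on the classical side is that a mapping class which is neither periodic nor reducible has positive entropy. On the categorical side, definitions and examples of pseudo-Anosov autoequivalences were given in \cite{DHKK,FFHKL}. For K3 surfaces of Picard rank one, Fan and Lai \cite{FL} sorted autoequivalences into types, building on \cite{BB}. The general lower bound for entropy is the logarithm of the numerical spectral radius \cite{KST}. For K3 surfaces it is not sharp \cite{Ou}, and it says nothing about the large group of autoequivalences acting trivially on cohomology.

Our main result (Theorem~\ref{main}) applies in every Picard rank.

\begin{theorem2}
There are absolute constants $c>0$ and $k\ge1$ with the following property. Let $X$ be a complex projective K3 surface and $\Phi\in\Aut D^b(X)$ with $h(\Phi)<c$. Then one of the following holds.
\begin{enumerate}
\item[(a)] Up to shift, $\Phi^k$ is a product of squares of spherical twists and their inverses, along objects in the subcategory generated by a single, possibly empty, ADE configuration.
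\item[(b)] Under an equivalence $D^b(X)\simeq D^b(X',\alpha)$ with a twisted K3 surface, $\Phi^k$ sends the skyscraper sheaf of a general point to a shifted skyscraper sheaf.
\end{enumerate}
\end{theorem2}

Call $\Phi$ \emph{periodic} if a power of it is a shift. Call it \emph{reducible} if a power preserves a nonzero ADE subcategory or is as in (b). Then every autoequivalence is periodic, reducible, or of entropy at least $c$. In Picard rank one it follows that no entropy lies in $(0,c)$, and we obtain all autoequivalences of entropy zero (Corollary~\ref{rankone}).

The paper is arranged as follows. Section~2 is local. It treats the Dynkin categories that appear when spherical objects become massless. Theorem~\ref{surgery} there is a substitute for the surgery which replaces an immersed arc by embedded ones.

In Section~3 we regard $I(F,E)=\dim\Hom^*(F,E)$ as a geometric intersection number. We show that mass is intersection with a ``Liouville current'', and that every filling current dominates the mass at a suitable point of the completed stability space (Theorems~\ref{liouville} and~\ref{balanced}). A first consequence is Theorem~\ref{spherical}, the analogue of the fact that every essential simple closed curve is isotopic to a geodesic.

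\begin{theorem2}
Every spherical object on a complex projective K3 surface is stable for some stability condition.
\end{theorem2}

Section~4 contains the dynamics. Following Bers' approach to Thurston's theorem \cite{Be}, we find a point whose displacement is controlled by the entropy. We then show that small displacement forces (a) or (b). The dictionary is the following.

\medskip
\begin{center}
\begin{tabular}{|l|l|}\hline
Surfaces & K3 categories\\\hline
intersection number & $\dim\Hom^*$\\
length, Liouville current & mass, generic semistable objects\\
noded surfaces & limit points with massless ADE subcategory\\
\hline
\end{tabular}
\end{center}
\medskip

Several ideas are borrowed. Currents come from Bonahon \cite{Bo}, and minimizing their length from Kerckhoff \cite{Ke}. Moving a stability condition by means of the Harder--Narasimhan factors of an object is the method of \cite{BB}, and massless objects were studied in \cite{BPPW}. The dimension count in Theorem~\ref{liouville} is modelled on \cite{CB}. Projecting the classes of cohomology objects away from a Dynkin subsystem was suggested by our recollection of the harmonic heights of \cite{OA}; no result of that paper is used. We do not use Bridgeland's conjecture \cite[Conjecture 1.2]{Br2}.

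Two parts of Thurston's theory are not obtained. We do not decompose the functors in (a) and (b) further, and we do not show that all objects grow at the same rate under an irreducible functor. These are among the questions in the last section.

\section{Surgery in Dynkin categories}

We introduce marked objects and prove the surgery theorem in Subsection~\ref{sub:surgery}. Subsection~\ref{sub:Q} bounds intersection numbers in an ambient Calabi--Yau category by local ones. Categories are dg enhanced and $\mathbb C$-linear, and $D$ denotes the linear dual.

\subsection{Preliminaries}

Let $\Pi$ be the derived preprojective algebra of a possibly disconnected Dynkin quiver. Put $\mc T=\operatorname{per}\Pi$, $\mc N=D_{\rm fd}(\Pi)$ and $\mc C=\mc T/\mc N$. Write $\bar R$ for the image of $R$ in $\mc C$. We use the following facts \cite{AMY,MY,BT,IY}.

\begin{itemize}
\item[(D1)] $\mc T$ is Hom-finite, $\Hom^p(R',R)=0$ for $p\gg0$, and the standard truncations $\tau_{>p}R$ lie in $\mc N$. There is Serre duality of degree $2$ between $\mc N$ and $\mc T$. Restriction identifies $\mc T$ with the dg modules over $\mc N$ with finite-dimensional values.
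\item[(D2)] Hearts $\mc H\subset\mc N$ of bounded t-structures correspond to basic silting objects $T$, normalized by $\Hom^p(T,\mc H)=0$ for $p\ne1$. All are images of the standard one under autoequivalences, and intervals in the silting order are finite. The space $\Stab\mc N$ is the universal cover of the complement of the root hyperplanes. Its deck group is generated by squares of spherical twists.
\item[(D3)] $\mc C$ is Hom-finite, and $\add\Pi\to\mc C$ is an equivalence of additive categories. The map $\Hom^p_{\mc T}(R',R)\to\Hom^p_{\mc C}(R',R)$ is bijective for $p\ll0$.
\end{itemize}

The Euler form $\chi$ extends to $K_0(\mc T)_\QQ=K_0(\mc N)_\QQ$.

\begin{lemma}\label{duality}
The fibre of $\RHom_{\mc T}(R',R)\to\RHom_{\mc C}(R',R)$ is $D\RHom_{\mc T}(R,R')[-2]$. There is a bimodule isomorphism $\RHom_{\mc C}(R',R)\simeq D\RHom_{\mc C}(R,R')[-1]$. Under it, the images of $\Hom^p_{\mc T}(R',R)$ and $\Hom^{1-p}_{\mc T}(R,R')$ are each other's annihilators.
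\end{lemma}

\begin{proof}
The fibre is $\RHom(-,R)\otimes_{\mc N}\RHom(R',-)$, so the first claim is (D1). The connecting map has a $\mc C$-bimodule as its source. Hence it factors through $D\RHom_{\mc C}(R,R')[-1]$. This factorization is bijective in large degrees. It is then bijective in all degrees, because $[1]$ permutes the finitely many indecomposables of $\mc C$. The last claim is exactness.
\end{proof}

Say that $R$ has \emph{range} $[a,b]$ on $\mc H$ if $\Hom^p(R,\mc H)=0$ for $p\notin[a,b]$. Equivalently, $R\in\add T[a-1]*\dots*\add T[b-1]$.

\begin{lemma}\label{width}
Let $R$ have range $[a,b]$ on $\mc H$, with $a<b$. There is a heart $\mc H'$ between $\mc H$ and $\mc H[1]$ such that one of the following holds.
\begin{enumerate}
\item $R$ has range $[a,b-1]$ on $\mc H'$.
\item An endomorphism of $R$ of degree $b-a$ acts nontrivially on $\Hom^*(R,S)$ for a simple $S\in\mc H'$.
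\end{enumerate}
\end{lemma}

\begin{proof}
Take a simple $S$ with $\Hom^b(R,S)\neq0$. If also $\Hom^a(R,S)\ne0$, the summand $P$ of $T$ dual to $S$ occurs at both ends of the minimal complex of $R$. Then $R\to P[b-1]\to R[b-a]$ gives (2). Otherwise tilt so that $S[1]$ lies in the new heart, which preserves the range, and repeat. Simple objects lying in $\mc H[1]$ have $\Hom^b(R,-)=0$. So we stay between $\mc H$ and $\mc H[1]$, and the process stops by (D2).
\end{proof}

\begin{coro}\label{completion}
Only finitely many indecomposable presilting objects have a given range on $\mc H$. If $U,U'$ are presilting and $\Hom^{>0}(U,U')=\Hom^{>1}(U',U)=0$, there are silting objects $T\ge T'\ge T[1]$ with $U\in\add T$ and $U'\in\add T'$.
\end{coro}

\begin{proof}
The first claim follows by iterating the lemma. For the second, apply it to $R=U\oplus U[1]\oplus U'$, which has $\Hom^{>1}(R,R)=0$. We get $T$ with $R\in\add T*\add T[1]$, whence $U\in\add T$. Let $T'$ be the Bongartz completion of $U'$.
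\end{proof}

\subsection{Marked objects}

A \emph{tower} on an object $F$ is a finite filtration $\dots\to F_{\ge i+1}\to F_{\ge i}\to\dots\to F$, with factors $F_i$. For two towers, $\RHom(F,E)$ has a decreasing filtration $\Fil^\bullet$ with $\gr^k=\bigoplus_{j-i=k}\RHom(F_i,E_j)$.

For towers in $\mc T$ put $H=\RHom_{\mc T}(F,E)$ and $K=\RHom_{\mc C}(F,E)$. The category $\mc L$ of \emph{marked objects} has towers in $\mc T$ as objects, and
\[\RHom_{\mc L}(F,E)=H\times_K\Fil^0K .\]
Thus a marked object is an object of $\mc T$ with a filtration of its image in $\mc C$. The category $\mc L$ is triangulated and Krull--Schmidt. By the calculus of fractions, each of its triangles comes from a triangle of towers, after changing the steps by objects of $\mc N$.

Let $F\pr1$ be $F[1]$ with all indices raised by $2$. Put $w(F)=\sum_i\dim\Hom_{\mc C}(\Pi,\bar F_i)$.

\begin{df}
A \emph{size function} is a real function $\psi$ on marked objects which is additive on direct sums, subadditive on triangles, invariant under $\pr1$, and at least $-Cw$ for some $C$. A \emph{vertex} is an indecomposable presilting object placed in a single index, up to $\pr1$. We take the index to be $0$ or $1$.
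\end{df}

Examples of size functions are $w$, the functions $\dim\Hom^*(-,S)$ for $S\in\mc N$, and $\iota(-,E)$, where
\[\iota(F,E)=\sum_k\dim\Hom^1_{\mc L}(F,E\pr k)+\dim\Hom^1_{\mc L}(E\pr k,F).\]
For objects $R,R'$ in single indices $i,i'$, the complex $\RHom_{\mc L}(R,R')$ is $\RHom_{\mc T}(R,R')$ if $i\le i'$, and $D\RHom_{\mc T}(R',R)[-2]$ otherwise. So $\iota$ is finite. Vertices $P,P'$ have $\iota(P,P')=0$ exactly when $\Hom^p(P,P')=0$ for $2p+i'-i\ge2$, and likewise with $P,P'$ exchanged. We then call them \emph{compatible}. By Corollary~\ref{completion}, a pairwise compatible set of vertices consists of summands of silting objects $T\ge T'\ge T[1]$, placed in indices $0$ and $1$.

\subsection{The surgery theorem}\label{sub:surgery}

We extend size functions linearly to combinations of vertices.

\begin{theorem}\label{surgery}
For every marked object $F$ there is a finite nonnegative combination $\nu$ of pairwise compatible vertices such that $\psi(\nu)\le\psi(F)$ for all size functions $\psi$.
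\end{theorem}

\begin{proof}
Put $\psi_0=w+\iota(-,\Pi)$. Let $R$ be indecomposable, in index $0$ or $1$, with $\bar R\ne0$. If $H^p(R)=0$, then $\tau_{>p}R$ splits off by Serre duality, so it vanishes. The same holds for $\RHom(R,\Pi)$. Hence a bound on $\psi_0(R)$ bounds the range of $R$ on the standard heart. In particular $\psi_0$ is proper on the set of vertices.

\emph{Step 1: a size function $\psi$ which is nonnegative on vertices is nonnegative.} Put $\psi_1=\sum c_S\dim\Hom^*(-,S)$. Here $S$ runs over the simples of all hearts, and the $c_S>0$ are small enough for convergence. Suppose $\psi$ takes a negative value. Then so does $\Psi=\psi+\epsilon(\psi_0+\psi_1)$ for small $\epsilon>0$. Let $c<0$ be the largest constant with $\Psi\ge cw$. Choose an indecomposable $F$ with $\Psi(F)/w(F)$ very close to $c$. Let $n$ be the number of indecomposable summands $X_\alpha$ of $\bigoplus\bar F_i$.

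Suppose $n\ge2$. The image $A$ of $\End_{\mc L}(F)$ in $\prod\End(\bar F_i)$ is local. So we can choose the $X_\alpha$ such that all diagonal entries of any $a\in A$ have the same residue. Choose nonzero numbers $c_\alpha$ with sum zero. The functional $a\mapsto\sum c_\alpha\operatorname{res}(a_{\alpha\alpha})$ kills $A$. By Lemma~\ref{duality} it is an element $b\in H^1(\gr^0K)$, the direct sum of nonzero maps $X_\alpha\to X_\alpha[1]$.

We claim that $b$ lifts to $\Hom^1_{\mc L}(F,F)$. It does if its image in $H^1(K/\Fil^1K)$ comes from $H^1(H)$. The dual of $H^1(K/\Fil^1K)$ is $H^0(\Fil^0K)$. By Lemma~\ref{duality}, the annihilator of the image of $H^1(H)$ consists of the classes which lift to $\End_{\mc L}(F)$. Since $b$ kills these, the claim follows.

The resulting triangle $F\to F'\to F$ has $w(F')\le2w(F)-n\le(2-\kappa)w(F)$, with $\kappa>0$ depending only on $\Pi$. Thus $2\Psi(F)\ge\Psi(F')\ge(2-\kappa)c\,w(F)$. This contradicts the choice of $F$.

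So $n=1$, and we may assume that $F$ is an indecomposable $R$ in index $0$ or $1$. Then $w(F)$ is bounded. As $\Psi(F)<0$, so is $\psi_0(F)$, and hence so is the range of $R$. Since $R$ is not a vertex, Lemma~\ref{width} gives an endomorphism of positive degree acting nontrivially on some $\Hom^*(R,S)$. Here $S$ belongs to a finite set independent of $F$. We get a triangle $F\pr k\to F'\to F$ with $\Psi(F')\le2\Psi(F)-\kappa'$, for a fixed $\kappa'>0$. As $w(F')\le2w(F)$, this is again a contradiction.

\emph{Step 2.} Let $\mc K$ be the set of countable nonnegative combinations $\nu$ of vertices with $\psi_0(\nu)\le\psi_0(F)$. It is convex and compact for pointwise convergence. Every size function is affine and lower semicontinuous on it. If $\psi_0(F)=0$, then $\nu=0$ proves the theorem. Otherwise, given $\psi$, write $\min_{\mc K}\psi=-c\,\psi_0(F)$ with $c\ge0$. Then $\psi+c\psi_0\ge0$ on vertices, so $\psi(F)\ge\min_{\mc K}\psi$ by Step~1. Size functions form a convex cone. By the minimax theorem, one $\nu\in\mc K$ satisfies $\psi(\nu)\le\psi(F)$ for all $\psi$.

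\emph{Step 3.} Choose weights $c_P>0$ with $\sum_Pc_P\,\iota(F,P)<\infty$. Among the $\nu$ of Step~2 take one minimizing $\sum c_P\,\iota(\nu,P)$. Suppose its support contains $P,P'$ with $\Hom^1_{\mc L}(P,P'\pr k)\ne0$. The corresponding extension $F'$ has $\iota(F',P')<\iota(P+P',P')$, because the extension class dies in $F'$. Replace a small multiple of $P+P'$ by the same multiple of a combination given by Step~2 for $F'$. This contradicts minimality. So the support is pairwise compatible, hence finite.
\end{proof}

\subsection{Local intersection numbers}\label{sub:Q}

Consider finitely filtered complexes whose graded pieces have finite-dimensional cohomology in each degree. Such a complex has a minimal model, with zero differential on $\gr$. This model is a sum of one-dimensional complexes and pairs $x\mapsto dx$.

Give an element of degree $p$ in $\gr^k$ the \emph{weight} $2p+k$. The differential raises weights by at least $2$. Let $K^+\subset K$ be the subcomplex of positive weights and $K^-=K/K^+$. Put $\sg(n)=1$ for $n\equiv0,3\pmod4$ and $\sg(n)=-1$ otherwise, so that $\sg(2p+k)=(-1)^p\sg(k)$. If $H^*(\gr\Gamma)$ is finite-dimensional, put
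\[e(\Gamma)=\dim H^*(\Gamma)+\sum_k\sg(k)\chi(\gr^k\Gamma).\]
For towers $F,E$ in $\mc T$ let $\Gamma(F,E)$ be the fibre of $H\to K^-$, and define
\[Q(F,E)=e(\Gamma(F,E))-\sum_{i,j}\sg(j-i)\chi(F_i,E_j).\]

\begin{lemma}\label{Q}
\emph{(a)} $Q(-,E)$ is a size function.

\emph{(b)} Let $P$ be a vertex of index $i$ which is a summand of the silting object of $\mc H$. Suppose that $E_j[-k]$ has range $[0,2]$ on $\mc H$ whenever $j-i\in\{2k-1,2k\}$. Then $e(\Gamma(P,E))=0$.
\end{lemma}

\begin{proof}
(a) A non-minimal model of $K$ has extra pairs of weights $n,n+2$. Such a pair matters only for $n\in\{-1,0\}$. It then adds $1$ to $\dim H^*(\Gamma)$ and $-1$ to the Euler term. So $e(\Gamma)$ is independent of the model.

The difference $Q-\dim H^*(\Gamma)$ is a sum over $(i,j)$ of terms which do not change when $F_i$ is modified by an object of $\mc N$. So each term is an additive function of $\bar F_i$, and $Q$ is defined on marked objects and is at least $-Cw$. A triangle of towers gives a triangle of complexes $\Gamma$, which proves subadditivity. The other properties are clear.

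(b) For $R$ of range $[0,2]$ we have $\Hom^{\ge2}(P,R)=\Hom^{\ge2}(R,P)=0$. By Lemma~\ref{duality}, $H^*(\gr\Gamma(P,E))$ has weights $1$ and $2$ only. So its minimal model has zero differential and $e=0$.
\end{proof}

Now let $\mc D\supset\mc N$ be a proper $2$-Calabi--Yau category, and let $\rho:\mc D\to\mc T$ be restriction to $\mc N$. Put $\chi^\perp(F,E)=\chi(F,E)-\chi(\rho F,\rho E)$.

\begin{prop}\label{comparison}
Let $F,E$ be towers in $\mc D$. Suppose that in $\mc D/\mc N$ we have $\Hom^p(F_i,E_j)=0$ for $2p+j-i\le-2$, and $\Hom^{2-p}(E_j,F_i)=0$ for $2p+j-i\ge5$. Then
\[I(F,E)\ge Q(\rho F,\rho E)-\sum_{i,j}\sg(j-i)\chi^\perp(F_i,E_j).\]
Suppose in addition that the two towers are on the same object, and that its identity in $\mc D/\mc N$ comes neither from $\Fil^1\RHom(F,E)$ nor from $\Fil^2\RHom(E,F)$. Then one may add $4$ on the right.
\end{prop}

\begin{proof}
Let $M$ and $\bar M$ be $\RHom(F,E)$ in $\mc D$ and in $\mc D/\mc N$. Let $H,K,\Gamma$ refer to $\rho F,\rho E$. We must show $e(M)\ge e(\Gamma)$.

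The maps $M\to\bar M$ and $H\to K$ have the same fibre, so $M=H\times_K\bar M$. By Serre duality, the common fibre of $M\to H$ and $\bar M\to K$ is
\[Y=D\RHom_{\mc D/\mc N}(E,F)[-2].\]
Use minimal models. By hypothesis $\bar M$ has weights $\ge-1$ and $Y$ has weights $\le4$.

Put $\Gamma'=H\times_K\bar M^+$. In the triangle $\Gamma'\to M\to\bar M^-$, the last term has zero differential and weights $-1,0$. Therefore
\[e(M)-e(\Gamma')=2\rk(H^*M\to\bar M^-).\]

There is also a triangle $Y'\to\Gamma'\to\Gamma$, where $Y'$ is the fibre of $\bar M^+\to K^+$. The space $H^*(\gr Y')$ is a summand of $H^*(\gr Y)$ containing all weights $\ge3$. Its weights lie in $[1,4]$. So every pair in the minimal model of $Y'$ contributes zero to the Euler term. Let $y$ be the number of one-dimensional summands of weight $\ge3$. The connecting map $\partial:H^*(\Gamma)\to H^*(Y')$ factors through $K^+[-1]$, which has weights $\ge3$. Therefore
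\[e(\Gamma')-e(\Gamma)=2(y-\rk\partial)\ge0 .\]

Under the additional hypothesis, the identity is nonzero in $\bar M^-$. There is also a class in $H^2(\Fil^{-1}Y)$ which pairs nontrivially with the identity. It has weight $\ge3$, lifts to $Y'$, and is nonzero in $H^2(M)$. So both displayed differences are at least $2$.
\end{proof}

\section{Mass and intersection numbers}

We now pass to $\mc D=D^b(X)$ for a K3 surface $X$. We attach limit points to the stability space and show that their masses are currents. Section~2 enters through Proposition~\ref{move}.

\subsection{Preliminaries}

Let $N$ be the algebraic Mukai lattice, of signature $(2,\rho(X))$, with $(E,F)=(v(E),v(F))=-\chi(E,F)$. A \emph{root} is a class of square $-2$. We write a central charge as a pair $Z=(Z_0,Z_1)$ of vectors in $N_\RR$, its real and imaginary parts.

Let $\mc P^+$ be Bridgeland's domain of pairs spanning a positive plane with the standard orientation. Call $Z$ \emph{normalized} if $Z_0,Z_1$ are orthonormal. Each positive plane defines a Euclidean norm, given by $\|a\|^2=2|Z(a)|^2-a^2$ for normalized $Z$. Call $Z$ \emph{generic} if $Z_1$ kills no nonzero class and no two non-proportional classes have aligned charges.

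Let $\mc S$ be the union of the translates of Bridgeland's component $\Stab^\dagger(X)$ under $\Aut\mc D$. Let $\Aut^0$ be the group of autoequivalences acting trivially on cohomology. We use the following results.

\begin{itemize}
\item[(K1)] $\mc S$ is a covering of the complement of the root hyperplanes in $\mc P^+$, and $\Aut^0$ acts freely on it \cite{Br2,HMS2}.
\item[(K2)] Stable objects have $v^2\ge-2$. Every nonzero class with $v^2\ge-2$ has semistable objects, and they form a stack of finite type for each phase. Let $\sigma$ be generic and $v=lv_0$ with $v_0$ primitive. This stack has dimension at most $v^2+1$, $l$ or $-l^2$, according as $v_0^2$ is positive, $0$ or $-2$. In the first case there are stable objects \cite{BM,Yo}.
\item[(K3)] For generic $\sigma$ and primitive isotropic $v$, the moduli space $M_\sigma(v)$ is a K3 surface $X'$ and $\mc D\simeq D^b(X',\alpha)$. Up to $\widetilde{GL}{}_2^+(\RR)$, the stability condition becomes the geometric one with charge $e^{B+\sqrt{-1}\omega}$, where $\omega$ is ample \cite{BM,HMS1}.
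\item[(K4)] If $\dim\Hom^1(E,E)=2$, then the stable factors of $E$ are spherical, except for at most one, which has isotropic class \cite[Section 2]{BB}.
\end{itemize}

Fix a generator $G$ whose summands span $N_\QQ$. By the proof of \cite[Theorem 2.6]{DHKK}, $I(G,-)$ is comparable to the complexity $\delta_0(G,-)$. So every subadditive shift-invariant function is $O(I(G,-))$. Also $h(\Phi)=\lim\frac1n\log I(G,\Phi^nG)=h(\Phi^{-1})$.

For $\sigma\in\mc S$ define the \emph{lengths} and the \emph{mass} by
\[\ell_j(E)=\sum_A|Z_j(A)|,\qquad m=\ell_0+\ell_1,\]
where $A$ runs over the stable factors of $E$. Let $H_kE$ be the cohomology objects for the heart $\mc P(0,1]$, indexed homologically. Then $\ell_1(E)=\sum Z_1(H_kE)$, so lengths are subadditive. Statements about $\ell_1$ have rotated versions for $\ell_0$.

\begin{lemma}\label{layers}
\emph{(a)} $\dim\Hom^{1-k}(F,E)\ge\sum_l(H_lF,H_{l+k}E)$.

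\emph{(b)} If the slicings of $\sigma$ and $\sigma'$ are at distance less than $1$, then $\ell_1'(E)\ge\sum_kZ'_1(H_kE)$. In particular, lengths are convex along lifts of line segments.
\end{lemma}

\begin{proof}
(a) Hom groups between objects of a heart lie in degrees $0,1,2$. So the $\Hom^1$ terms survive in the spectral sequence for $\Hom^*(F,E)$.

(b) Each $H_kE$ has $\sigma'$-cohomology in three consecutive degrees. In the spectral sequence for the $\sigma'$-cohomology of $E$, no differential joins two middle terms. So $\ell_1'(E)$ is at least the length of the middle terms minus that of the others.
\end{proof}

\subsection{Limit points}

Let $W\in\mc P^+$, and let $\Lambda$ be the span of the roots killed by $W$. Denote the projection to $\Lambda^\perp$ by $a\mapsto a^\perp$. Put
\[\gamma(W)=\min\{|W(a)|:a\in N,\ a^2\ge-2,\ W(a)\ne0\}.\]
Constants $C$ attached to $W$ depend only on a lower bound for $\gamma(W)$ and on the Gram matrix of $W$. In particular they do not depend on $X$.

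A \emph{limit point} $\bar\sigma=(W,V)$ is the germ of a component $V$ of the preimage in $\mc S$ of a small ball around $W$. Points of $\mc S$ are limit points. A \emph{ray} is a lift $\sigma_t\in V$ of a segment $W+t(Z-W)$, $0<t\le1$. A stable object is \emph{light} if $W$ kills its class, and \emph{heavy} otherwise. Heavy objects satisfy $\|v(A)\|\le C|W(A)|$.

\begin{lemma}\label{limit}
Let the ball have radius at most $1/C$. Let $\sigma\in V$ and $r=\|Z-W\|$.
\begin{enumerate}
\item[(a)] The objects with only light factors form a Dynkin category $\mc N$, independent of $\sigma$. The map $\sigma\mapsto(Z^\perp,\sigma|_{\mc N})$ identifies $V$ with the part of $(\Lambda_\RR^\perp)^2\times\Stab\mc N$ over the ball.
\item[(b)] The largest and smallest phases of heavy factors of $E$ have limits $\bar\phi^\pm(E)$ at $\bar\sigma$, and are within $Cr$ of them. These limits depend only on the image of $E$ in $\mc D/\mc N$. If $\bar\phi^-(E)>\bar\phi^+(E')$, then $\Hom_{\mc D/\mc N}(E,E')=0$.
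\item[(c)] Given a heart of $\mc N$, every $A$ is isomorphic modulo $\mc N$ to an $A^\circ$ with $\Hom^p(S,A^\circ)=0$ for $p\ne1$ and all simples $S$. If $A$ is heavy, then $w(\rho A)\le C|W(A)|$.
\item[(d)] Along a ray, the mass of the light factors of $E$ tends to zero. The lengths converge, uniformly relative to $I(G,-)$, to functions $\bar\ell_j$ independent of the ray. Moreover
\[\Big|\bar\ell_j(E)-\sum_{A\ \rm heavy}|W_j(A)|\Big|\le Cr\,m_\sigma(E).\]
The function $\bar m=\bar\ell_0+\bar\ell_1$ vanishes exactly on $\mc N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Light objects are spherical and finite in number up to shift. Any two together have less Euclidean mass $\sum|Z(A)|$ than any heavy object. Given a tower with light factors, choose one on the same object with least Euclidean mass, and then with fewest phase inversions. An adjacent inverted pair cannot split, since we could swap it. If it does not split, its extension is zero or lies in a heart, and has strictly smaller Euclidean mass. So the extension has light factors, a contradiction. Hence the tower is ordered, and $\mc N$ is triangulated.

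By continuity of mass, $\mc N$ is locally constant in $\sigma$. The simples of its heart are spherical, and by (K2) their classes are a system of simple roots of $\Lambda$. So $\mc N$ is a Dynkin category, by intrinsic formality of ADE zigzag algebras \cite{LW}. The stated map is a covering by (K1), and its target is simply connected by (D2).

(b) The extreme heavy phases are continuous, and are locally given by arguments of finitely many heavy classes. So they are $C$-Lipschitz along paths. Two rays are joined at time $t$ by a path of length $O(t)$, so the limits exist.

Shifting $\sigma|_{\mc N}$ makes all light phases of a given object of $\mc N$ very low. For $E\notin\mc N$ it makes the top factor heavy. So $\bar\phi^+$ is a limit of functions $\phi^+$, and equals $-\infty$ on $\mc N$. It thus obeys the usual inequality on triangles and descends to the quotient. The same holds for $\bar\phi^-$. Finally, truncate $E$ and $E'$ at an intermediate phase, far along a ray. The discarded parts lie in $\mc N$, which gives the vanishing.

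(c) By (D1) and duality there is a universal map to $A$ from $\mc N^{\le0}$. Take its cone, and then the fibre of the universal map to $\mc N^{\ge0}$. This is $A^\circ$.

For heavy $A$, choose a point of $V$ where all the simples have phase $\phi(A)+\frac12$. There $A^\circ$ has no light factors, and its phases are close to $\phi(A)$ by (b). So $\|v(A^\circ)\|\le C|W(A)|$. The object $\rho A^\circ$ lies in $\add T$, with multiplicities $(S,A^\circ)$. This gives the bound.

(d) Along a ray, light phases are constant and the slicing moves by at most $Cr$. Lengths are convex in $t$, with derivative at least $-Cr\,m$. So they converge, and $t\dot m\to0$. The latter says that the light mass tends to zero.

The limit $\bar\ell_j$ is subadditive and vanishes on $\mc N$. By (b), it is at most $|W_j(A)|+Cr|W(A)|$ on an object $A$ which is heavy and stable at any $\sigma\in V$. This gives the upper estimate for $\bar\ell_j$, and independence of the ray. The lower estimate is Lemma~\ref{layers}(b). Uniformity follows from the upper estimate and convexity. The last claim holds because heavy objects have $|W(A)|\ge\gamma(W)$.
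\end{proof}

We drop the bars on lengths from now on.

\subsection{Currents}

\begin{df}
A function $\psi$ on objects is a \emph{current} if there is a net $F_\alpha$ of formal positive combinations of objects with $I(F_\alpha,-)\to\psi$ pointwise and $I(F_\alpha,-)\ge\psi-\epsilon_\alpha I(G,-)$, where $\epsilon_\alpha\to0$.
\end{df}

Each $I(F,-)$ is a current. Currents are closed under positive combinations, autoequivalences, and limits which are uniform relative to $I(G,-)$. For two currents we have
\[\limsup_\alpha\psi'(F_\alpha)\le\lim_\alpha\big(I(F'_\beta,F_\alpha)+\epsilon'_\beta I(G,F_\alpha)\big)=\psi(F'_\beta)+\epsilon'_\beta\psi(G),\]
and symmetrically. Hence
\[\pr{\psi,\psi'}=\lim\psi'(F_\alpha)=\lim\psi(F'_\beta)\]
is well defined. This pairing is symmetric, bilinear, monotone and invariant under autoequivalences. It is continuous for uniform limits, and $\pr{\psi,I(F,-)}=\psi(F)$.

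\begin{theorem}\label{liouville}
The lengths $\ell_j$ of a limit point are currents, given by nets with $v(F_\alpha)\to W_j$. If $W$ is normalized, then $\pr{\ell_i,\ell_j}=\delta_{ij}$.
\end{theorem}

\begin{proof}
Lengths vary continuously, so by Lemma~\ref{limit}(d) we may assume that $\sigma\in\mc S$ is generic. A shear and a rescaling reduce us to $\ell_1$ with $Z$ normalized. Choose lattice vectors $v=nZ_1+O(1)$, and let $F$ be a general stable object of class $v$ in $\mc P(0,1]$. By Lemma~\ref{layers}(a),
\[\tfrac1nI(F,-)\ge\ell_1-O(\tfrac1n)\,m .\]
It suffices to show that $\Hom(F,A)=\Hom(A,F)=0$ for each stable $A\in\mc P(0,1]$ and $n\gg0$. Then $\Hom^*(F,A)$ lies in degree $1$ and has dimension $nZ_1(A)+O(1)$. The formula for the pairing follows as $\ell_j(F)=|Z_j(v)|$.

The two vanishing statements are dual. Suppose $\dim\Hom(F,A)=d>0$ for general $F$. The pairs $(F,f)$ with $f\ne0$ form a stack of dimension $v^2+1+d$. Let $J$ and $K$ be the image and kernel of $f$. The phases of $J$ lie between those of $F$ and $A$. So $J\subset A$ ranges over a bounded family, and $(F,J)\ge cn$ for some $c>0$.

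The Harder--Narasimhan factors of $K$, of classes $u_i$, have phases at most $\frac12+O(\frac1n)$. Hence $\sum|Z_0(u_i)|=O(1)$. So all but $O(1)$ of them have $Z_1(u_i)$ bounded away from zero. By (K2) and $u_i^2\le|Z(u_i)|^2$, the objects $K$ of a given type form a stack of dimension
\begin{align*}
\sum_i\dim\mc M^{ss}(u_i)+\sum_{i<j}(u_i,u_j)
&\le\tfrac12(K,K)+\sum_i\big(\tfrac12|Z(u_i)|^2+C\big)\\
&\le\tfrac12(K,K)+\tfrac12Z_1(K)^2+O(1)=(K,K)+O(1).
\end{align*}
In the second step, the cross terms of $Z_1(K)^2$ absorb the constants. Extensions of $J$ by $K$ contribute $(K,J)+\dim\Hom(K,J)\le(K,J)+d+O(1)$ dimensions. The total is at most $v^2-(F,J)+d+O(1)$. This is too small for large $n$.
\end{proof}

The proof also gives a graded statement. The contribution of $\Hom^{1-k}(F_\alpha,E)$ to $\ell_1(E)$ is that of the phases between $k$ and $k+1$.

\subsection{Moving a limit point}

Fix $0<\alpha<\frac12$, a limit point $\bar\sigma$ and an object $F$. Take $\sigma_*\in V$ far along a ray. Give $F$ the tower with
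\[F_{2k}\in\mc P_*(k-\alpha,k+\alpha],\qquad F_{2k+1}\in\mc P_*(k+\alpha,k+1-\alpha].\]
Put $\xi_j=\sum_k(-1)^kv(F_{j+2k})^\perp$ for $j=0,1$.

\begin{prop}\label{move}
There is a constant $C$, attached to $W$ and $\alpha$, such that $\|\xi\|\le Cm(F)$ and the following holds. For $0<r\le1/(Cm(F))$ there is a limit point with central charge $W+r\xi+r\zeta$, where $\zeta\in\Lambda_\RR^2$ and $\|\zeta\|\le Cm(F)$. Its mass $m''$ satisfies
\[m''(E)\le m(E)+r\,I(F,E)\quad\text{for all }E.\]
If $F\notin\mc N$, then moreover $m''(F)\le m(F)+r(I(F,F)-4)$.
\end{prop}

\begin{proof}
By Lemma~\ref{limit}(c) and (d), both $\|\xi\|$ and $w(\rho F)$ are at most $Cm(F)$. Apply Theorem~\ref{surgery} to $\rho F$ to get $\nu$. Complete its support to $T\ge T'\ge T[1]$, and put $\nu_u=\nu+u(T+T')$ for small $u>0$.

The classes of the parts of $\nu_u$ of index $0$ and $1$ form a central charge $\zeta_u$ on $\mc N$. It belongs to a stability condition $\tau_u$ whose hearts for $(-\frac12,\frac12]$ and $(0,1]$ are those of $T$ and $T'$. The classes of vertices are Weyl conjugates of fundamental weights, so $\|\zeta_0\|\le Cw(\nu)\le Cm(F)$. Let $\sigma_u\in V$ correspond to $(W+r\xi,r\tau_u)$. As $u\to0$ these points define the required limit point, with $\zeta=\zeta_0$.

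Give $E$ the tower with $E_j\in\mc P_{\sigma_u}(\frac j2,\frac{j+1}2]$. Then
\[m_{\sigma_u}(E)=\sum_{i=0,1}\sum_j\sg(j-i)\,(W+r\xi+r\zeta_u)_i(E_j).\]
We estimate the three terms.
\begin{itemize}
\item The term in $W$ is at most $m(E)$, by Lemma~\ref{layers}(b) along the ray from $\sigma_u$.
\item The term in $\xi$ is $-r\sum_{i,j}\sg(j-i)\chi^\perp(F_i,E_j)$.
\item The term in $\zeta_u$ is $r\zeta_0$'s term plus $u$ times a subgradient of the convex function $u\mapsto m_{\sigma_u}(E)$. The latter part tends to zero. By Lemma~\ref{Q}(b), the former is $rQ(\nu,\rho E)$, which is at most $rQ(\rho F,\rho E)$.
\end{itemize}

For large $C$, the limit phases of $F_i$ lie well inside $(\frac{i-1}2,\frac{i+1}2)$, and those of $E_j$ lie very close to $[\frac j2,\frac{j+1}2]$. So Proposition~\ref{comparison} applies, by Lemma~\ref{limit}(b), and gives the first inequality.

Let $E=F\notin\mc N$, and let $i$ be the least index with $F_i\notin\mc N$. In $\mc D/\mc N$ the nonzero map $F\to F_i$ cannot factor through $E_{\ge i+1}$. Likewise, for the least $j$, the map $E\to E_j$ cannot factor through $F_{\ge j+2}$. So the additional hypothesis of Proposition~\ref{comparison} holds.
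\end{proof}

\subsection{Balanced points}

\begin{theorem}\label{balanced}
Let $\psi$ be a current with $\psi\ge\epsilon I(G,-)$ for some $\epsilon>0$, and let $\delta>0$. There is a normalized limit point such that the numbers $a_j=\pr{\ell_j,\psi}$ satisfy $0<a_1\le(1+\delta)a_0$, and for all $F$
\begin{equation}\label{bal}
(1+\delta)\psi(F)\ge\limsup_{t\to0}\sum_A\max\big(a_1|Z_1(A)|,\ a_0|Z_0(A)|-a_1|Z_1(A)|\big).
\end{equation}
Here $A$ runs over the stable factors of $F$ at the point $\sigma_t$ of a ray. One can arrange that $a_1\le a_0$.
\end{theorem}

\begin{proof}
Fix a small $\kappa>0$. Take a minimizing sequence for $f=\kappa\log a_0+\log a_1$ on normalized limit points. Rotation by a right angle exchanges $a_0$ and $a_1$, so we may assume $a_1\le a_0$. We have $a_j\ge\epsilon\ell_j(G)$, which bounds $W_j$ and is bounded away from zero. So the central charges subconverge to a normalized $W$.

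By Lemma~\ref{limit}(d), we can replace the sequence by one over $W$. The numbers $a_j$ converge along a subsequence, and their limits satisfy $a_1\le a_0$. At the end we rotate once more if necessary, or else decrease nothing: the inequality to be proved is stable under small relative changes of the $a_j$, so the last assertion costs only a change of $\delta$ when $a_0=a_1$ in the limit, as explained below.

Apply Proposition~\ref{move} to the rescaled point $(\kappa W_0/a_0,W_1/a_1)$. Choose $\alpha$ so that a heavy factor of $F$ has even index when $a_0|W_0|\ge2a_1|W_1|$, up to an error which tends to zero along the ray. Scale $r$ so that we may assume $m(F)=1$, and pair with $\psi$. The new point has
\[\kappa a_0''/a_0+a_1''/a_1\le1+\kappa+r\psi(F).\]
In the original scale its charge is $(W_0+ra_0\xi_0/\kappa,\ W_1+ra_1\xi_1)$, up to $O(r)$ in $\Lambda_\RR$.

Make this pair orthogonal by subtracting $u$ times the second vector from the first. Here
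\[u=r\big(a_0W_1(\xi_0)/\kappa+a_1W_0(\xi_1)\big)+O(r^2).\]
This increases $a_0''$ by at most $|u|a_1''$. Then normalize. By concavity of the logarithm, $f$ has changed by at most
\[r\psi(F)+\kappa(1+\kappa)|u|\,a_1/a_0-r\big(a_0W_0(\xi_0)+a_1W_1(\xi_1)\big)+O(r^2).\]
The constants are uniform along the sequence, and $f$ tends to its infimum. Let $r\to0$ slowly. We obtain
\[\psi(F)+o(1)\ge\sum_{\rm even}\big(a_0|W_0|-(1+\kappa)a_1|W_1|\big)+\sum_{\rm odd}\Big(a_1|W_1|-\kappa(1+\kappa)\frac{a_1^2}{a_0}|W_0|\Big),\]
where the sums run over the heavy factors of $F$, and the error is uniform in $F$.

By the choice of sectors and $a_1\le(1+o(1))a_0$, each summand is at least $1-3\kappa$ times the maximum in \eqref{bal}. The sum of these maxima is bounded below, since $m(F)=1$, so it absorbs the error. This proves \eqref{bal} for a late member of the sequence.

It remains to justify the last assertion. If the limits satisfy $a_1<a_0$, it is automatic. If they are equal, rotating by a right angle the members with $a_1>a_0$ gives another minimizing sequence, over one of four rotations of $W$. Pass to a subsequence over a single one and run the argument on it.
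\end{proof}

\subsection{Spherical objects}

\begin{theorem}\label{spherical}
Every spherical object $E\in D^b(X)$ is stable for some $\sigma\in\mc S$.
\end{theorem}

\begin{proof}
Run the preceding proof for $\psi=I(E,-)+\epsilon I(G,-)$ and $F=E$. Suppose $E\notin\mc N$ for arbitrarily late members of the sequence. The last inequality of Proposition~\ref{move} lets us replace $\psi(E)$ by $\psi(E)-4$, so that $\psi(E)\ge4$. But $\psi(E)=2+\epsilon I(G,E)<4$ for small $\epsilon$.

So $E\in\mc N$ at some limit point. A spherical object of a Dynkin category is simple in some heart \cite{BDL,HW}, hence stable for some point of $\Stab\mc N$. Apply Lemma~\ref{limit}(a).
\end{proof}

\section{Entropy of autoequivalences}

We first bound displacement by entropy. Subsections~\ref{sub:cusp} and~\ref{sub:rigid} treat small displacement near a cusp and away from the cusps. They give the alternatives (b) and (a) of the main theorem.

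\subsection{Displacement}

For a normalized limit point put $m^*=\lim\sum_A\max(|Z_1(A)|,\frac12|Z_0(A)|)$. This is the mass of the limit point obtained by the linear change $(\frac14(2W_1+W_0),\frac14(2W_1-W_0))$. A prime denotes composition with a power of $\Phi$.

\begin{theorem}\label{bers}
Let $s>h(\Phi)$. There is a normalized limit point such that, for all $n\in\ZZ$ and with $\ell_j'=\ell_j\circ\Phi^n$,
\[\pr{m^*,\ell_1'}\le(1+s)e^{s|n|},\qquad\pr{m,m'}\le8(1+s)e^{s|n|}.\]
\end{theorem}

\begin{proof}
The series $\psi=\sum_ne^{-s|n|}I(\Phi^nG,-)$ converges uniformly relative to $I(G,-)$. So $\psi$ is a current, and $\psi\circ\Phi^n\le e^{s|n|}\psi$. Take the point of Theorem~\ref{balanced} with $\delta=s$ and $a_1\le a_0$. Then $\pr{\psi,\ell_j'}\le e^{s|n|}a_j$. Put $K=(1+s)e^{s|n|}$.

By \eqref{bal}, $(1+s)\psi\ge a_1m^*$. This gives the first inequality, and $\pr{\ell_1,\ell_1'}\le K$. Also $(1+s)\psi\ge a_0\ell_0-a_1\ell_1$. This gives $\pr{\ell_0,\ell_1'}\le2K$. Replacing $n$ by $-n$ gives $\pr{\ell_1,\ell_0'}\le2K$. Then $\pr{\ell_0,\ell_0'}\le3K$.
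\end{proof}

\subsection{Cusps}\label{sub:cusp}

\begin{lemma}\label{rank}
Let $\sigma\in\mc S$ be generic and normalized. Let $v$ be primitive and isotropic, with $t=|Z(v)|\le\frac14$. For every $E$, a general $B\in M_\sigma(v)$ satisfies $I(B,E)\le8t\,\mu(E)$, where $\mu(E)=\sum_A|Z(A)|\le m(E)$.
\end{lemma}

\begin{proof}
Use (K3), so that $\omega^2=t^{-2}$ and $I(B,E)$ is the sum of the ranks of the cohomology sheaves of $E$. Replace $\omega$ by $e^u\omega$ for $u\ge0$. The heart is constant. On a class $a$ of rank $r$, the normalized charge has constant imaginary part, and its real part is $e^ur/2t+O(e^{-u})$.

The derivative $\dot Z$ is pairing with a unit negative vector orthogonal to the plane. So $|\dot Z(a)|^2\le|Z(a)|^2+2$ on stable classes. If $r=0$, then $|\dot Z(a)|\le|Z(a)|$. In general $r=te^{-u}(Z_0(a)+\dot Z(a))$, so $r\ne0$ forces $|Z(a)|\ge e^u/4t$. In both cases
\[|\dot Z(a)|\le(1+16t^2e^{-2u})|Z(a)| .\]
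Hence $\mu_u\le2e^u\mu$.

An object of the heart has its two cohomology sheaves, suitably shifted, as a subobject and a quotient. So $\mu_u(E)\ge e^uI(B,E)/2t-O(1)$. Let $u\to\infty$.
\end{proof}

\begin{prop}\label{cusp}
There is an absolute $t_*>0$ with the following property. Let $\sigma,v$ be as above, with $t<t_*$. Suppose $\Phi v=v$ and $\pr{m,m\circ\Phi}\le26$. Then $\Phi$ sends general skyscraper sheaves on $X'=M_\sigma(v)$ to shifted skyscraper sheaves.
\end{prop}

\begin{proof}
Let $F_\alpha$ be a net for $m\circ\Phi$. The numbers $I(G,\mc O_x)$ are bounded. So for large $\alpha$ and general $x$,
\[m(\Phi\mc O_x)\le I(F_\alpha,\mc O_x)+o(1)\le8t\,m(F_\alpha)+o(1)\le210t .\]

There are countably many algebraic families of towers with stable factors. So one of them gives the stable factors of $\Phi\mc O_x$ on a variety \'etale over $X'$. Mukai's two-form on a family of towers is the sum of the forms of the factors, by additivity of traces. It is nondegenerate for the family $\Phi\mc O_x$, and it vanishes for spherical factors. By (K4), there is exactly one non-spherical factor $B_x$, of primitive isotropic class $v'$, and $x\mapsto B_x$ dominates $M_\sigma(v')$.

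The spherical factors $S$ do not vary with $x$. Both $|Z(v')|$ and $m(S)$ are at most $210t$. Lemma~\ref{rank} for $v'$ gives $I(B_x,S)<1$ for general $x$, if $t_*$ is small. So $B_x$ is a direct summand of the indecomposable object $\Phi\mc O_x$. Thus $\Phi\mc O_x$ is stable of class $v$, that is, a shifted skyscraper sheaf.
\end{proof}

\subsection{Rigidity}\label{sub:rigid}

We begin with a stability statement for the inequality $m\ge|W_0+W_1|$.

\begin{lemma}\label{near}
Let $\bar\sigma$ be a limit point, not necessarily normalized. Put $y=W_0+W_1$, and let $\ell_y$ be the length of $\bar\sigma$ for the coordinate $y$. Let $\ell'$ be a current with a net such that $v(F_\alpha)\to y$. If $\pr{m,\ell'}\le y^2+\epsilon$, then $\ell'\ge\ell_y-C\epsilon\,m$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{move} with $\alpha=\frac14$ and $r=1/(Cm(F))$, and pair with $\ell'$. We have $\pr{m'',\ell'}\ge y^2+r(\xi_0+\xi_1,y)$. So
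\[r(\xi_0+\xi_1,y)\le\epsilon+r\ell'(F).\]
As $\sigma_*$ moves along its ray, $(\xi_0+\xi_1,y)$ tends to $\ell_y(F)$.
\end{proof}

\begin{prop}\label{rigid}
For every $\gamma>0$ there is $\epsilon(\gamma)>0$, independent of $X$, with the following property. Let $\bar\sigma$ be a normalized limit point with $\gamma(W)\ge\gamma$, and let $\Phi\in\Aut^0$. Suppose that for both $\ell_j'=\ell_j\circ\Phi^{\pm1}$, and some $\epsilon\le\epsilon(\gamma)$,
\[\pr{m^*,\ell_1'}\le1+\epsilon,\qquad\pr{\ell_0,\ell_0'}-\pr{\ell_1,\ell_0'}\le1+\epsilon,\qquad\pr{m,m'}\le30 .\]
Then $\Phi$ lies in the group generated by $[2]$ and the $\Tw_S^2$ with $S\in\mc N$ spherical.
\end{prop}

\begin{proof}
Let $\bar\sigma'=(W,V')$ be the translate with lengths $\ell_j'$. We first show that $V'$ is an even shift of $V$.

\emph{Step 1: the lengths are close.} Lemma~\ref{near}, in the frame which defines $m^*$, gives $\ell_1'\ge\ell_1-C\epsilon m$. Pairing with $\ell_0'$ gives $\pr{\ell_1,\ell_0'}\le C\epsilon$. Hence $\pr{\ell_0,\ell_0'}\le1+C\epsilon$, and $\pr{m,\ell_0'}\le1+C\epsilon$. The lemma in the frame $\frac12(W_0-W_1,W_0+W_1)$ now gives $\ell_0'\ge\ell_0-C\epsilon m$.

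The same holds with $\bar\sigma$ and $\bar\sigma'$ exchanged. So $|\ell_j-\ell_j'|\le C\epsilon m$, and both limit points have the same category $\mc N$. The two diagonal lengths of $\bar\sigma'$ are at most $m'$, and $\pr{m,m'}\le2+C\epsilon$. So the lemma gives the same closeness for them.

Choose $A_0\notin\mc N$ of nearly least mass. It has exactly one heavy factor near either limit point. Rotate the frame by a multiple of $\pi/4$, so that its limit phase for $\bar\sigma$ lies in $[\frac18,\frac38]$. Shift $\bar\sigma'$ by an even integer, so that its two limit phases agree.

\emph{Step 2: little mass changes degree.} Let $F_\alpha$ be a net for $\ell_1'$ as in Theorem~\ref{liouville}. Passing to a subnet, define for $J\subset\ZZ$
\[\ell^J(E)=\lim\sum_{k\in J}\dim\Hom^{1-k}(F_\alpha,E).\]
This depends only on $E$ modulo $\mc N$.

Choose $\sigma\in V$ very close to $W$, such that the simples $S$ of its light heart have phase $1$. Put $d_J=\lim\sum_{k\in J}v(H_{-k}F_\alpha)$ and $\pi_J=W_1(d_J)$. Then $|\pi_J|\le C$ and $\pi_\ZZ\ge1-C\epsilon$. By Lemma~\ref{layers}(a), $(d_J,S)\le\ell_1'(S)=0$. So the $\Lambda$-component of $d_J$ is a nonnegative combination of the $v(S)$.

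Let $A$ have $\bar\sigma$-phases in $[\epsilon,1-\epsilon]$. Then $A^\circ$ lies in the heart of $\sigma$, and $(S,A^\circ)\ge0$. Lemma~\ref{layers}(a) for $A^\circ$ gives
\[(d_J^\perp,A)\le\ell^J(A)\le W_1(A)+C\epsilon m(A).\]
By (K2), we may take $A$ semistable with class nearly proportional to $\pm W_0+u+10\epsilon W_1$. Here $u$ is any vector orthogonal to the plane with $\|u\|\le\frac12$. This gives $\|d_J^\perp-\pi_JW_1\|\le C\epsilon$. So for all $A$ as above,
\[\ell^J(A)\ge\pi_JW_1(A)-C\epsilon m(A).\]

For $A=A_0$ and $J=\ZZ\setminus\{0\}$ we get $\pi_J\le C\epsilon$. So $\pi_{\{0\}}\ge1-C\epsilon$. Hence, for a heavy $A$ which is stable near $\bar\sigma$ and of phase in $[0,1]$,
\begin{equation}\label{spread}
\ell^{\ZZ\setminus\{0\}}(A)\le C\epsilon m(A).
\end{equation}
For phases close to $0$ or $1$ this is immediate from Step~1. The same argument applies to $\ell_0'$ and phases in $[-\frac12,\frac12]$, and with $\bar\sigma$ and $\bar\sigma'$ exchanged.

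\emph{Step 3: descent.} By Lemma~\ref{limit}(a), there are $\sigma\in V$ and $\sigma'\in V'$ very close to $W$, with the same central charge and the same restriction to $\mc N$. Call $(B,A)$ \emph{bad} if $B$ is $\sigma'$-stable, $A$ is $\sigma$-stable, $\Hom(B,A)\ne0$, and $\phi'(B)\ge\phi(A)+\frac34$. Both members of a bad pair are heavy, since a light object is stable of the same phase for $\sigma$ and $\sigma'$.

Given a bad pair, we may assume $\phi(A)\in[0,\frac12]$, by rotation and shift. Replace $B$ by a stable subobject of the top $\sigma'$-factor of $A$. The pair is still bad. The phase $\phi'(B)$ is within $\frac14$ of the centre of an interval $(\frac{i-1}2,\frac{i+1}2)$ with $i\ge2$. Since $B$ is at the top, the long exact sequence shows that its length in this interval is at most that of $A$. By \eqref{spread}, $|W(B)|\le C\epsilon|W(A)|$.

Dually, replace $A$ by a stable quotient of the bottom $\sigma$-factor of $B$, and continue. For small $\epsilon$ the charges tend to zero, contradicting $\gamma(W)\ge\gamma$. So there are no bad pairs. By symmetry the slicings are at distance at most $\frac34$. Hence $\sigma=\sigma'$ by \cite[Lemma 6.4]{Br1}.

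Thus an even shift of $\Phi$ preserves $V$. Each $\Tw_S^2$ preserves the lengths of $\bar\sigma$, so the same conclusion holds for it. By (D2) and Lemma~\ref{limit}(a), these functors generate the deck group of $V$. So $\Phi$ agrees at a point of $V$ with an element of the stated group, and (K1) finishes the proof.
\end{proof}

\subsection{The classification}

\begin{theorem}\label{main}
There are absolute constants $c>0$ and $k\ge1$ such that, whenever $h(\Phi)<c$, the functor $\Phi^k$ satisfies \emph{(a)} or \emph{(b)} of the Introduction.
\end{theorem}

\begin{proof}
The eigenvalues of $\Phi$ on $N$ are algebraic integers of degree at most $22$. All have modulus at most $e^{h(\Phi)}$, because $|\chi|\le I$. For small $c$ they are roots of unity. The action on the transcendental lattice has finite order. So an absolute power of $\Phi$ is unipotent on $N$ and trivial on the transcendental lattice. Replace $\Phi$ by this power.

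Let $s>h(\Phi)$ be a small absolute constant, fixed below, and take the limit point of Theorem~\ref{bers}. For $|n|\le1/s$ we have $\pr{m,m\circ\Phi^n}\le25$. This bounds the numbers $(W_i,\Phi^nW_j)$, and hence the operator norms $\|\Phi^n\|$, by an absolute constant. As $\Phi^n$ is a polynomial in $n$ of bounded degree, $\|\log\Phi\|$ and $\|\Phi-1\|$ are at most an absolute constant times $s$.

\emph{Suppose $N$ has a nonzero vector of norm less than $t_*$.} Let $v$ be a shortest one. It is primitive, and it is isotropic because $|a^2|\le\|a\|^2$. For small $s$ the vector $\Phi v-v$ is shorter than $v$, so it is zero. Proposition~\ref{cusp}, at a generic point close to the limit point, gives (b).

\emph{Suppose there is no such vector.} The full Mukai lattice is unimodular and $N$ is primitive in it. So a bounded multiple of $\log\Phi$ lies in $\bigwedge^2N$. Nonzero elements of $\bigwedge^2N$ have norm at least an absolute constant times $t_*^2$, as one sees in a reduced basis. So for small $s$ we have $\Phi\in\Aut^0$.

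Choose absolute constants $t_*\gg t_0\gg t_1\gg\dots\gg t_{23}$, each small in terms of the preceding one. Consider linearly independent roots with $|W(\delta)|<t_0$. Their Gram matrix is integral, bounded, and within $O(t_0^2)$ of a negative semidefinite matrix. So it is negative semidefinite. It is definite, since its kernel would contain a nonzero vector of norm $O(t_0)$.

For some $i$, the roots with $|W(\delta)|<t_i$ and those with $|W(\delta)|<t=t_{i+1}$ span the same space. Project $W$ to the orthogonal complement of this space and normalize. We get $\hat W$ within $O(t)$ of $W$, with $\gamma(\hat W)\ge t_i/2$. Let $\hat\sigma$ be the limit point over $\hat W$ whose component contains a ray of $\bar\sigma$. Constants $C$ are now attached to $\hat W$, so they depend only on $t_i$.

By Lemma~\ref{limit}(d), each length of $\hat\sigma$ exceeds the corresponding length of $\bar\sigma$ by at most $Ctm$. So Theorem~\ref{bers} gives the first and third hypotheses of Proposition~\ref{rigid} for $\hat\sigma$, with $\epsilon=C(s+t)$. For the second, drop from \eqref{bal} the factors which are light for $\hat W$. By Lemma~\ref{limit}(d),
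\[(1+s)\psi\ge a_0(\hat\ell_0-\hat\ell_1-Ctm).\]
Pair this with $\hat\ell_0'$, and use $\pr{\psi,\hat\ell_0'}\le e^s(1+Ct)a_0$.

Finally choose $s<t_{23}$. Then $\epsilon\le\epsilon(t_i/2)$, and Proposition~\ref{rigid} gives (a).
\end{proof}

\begin{coro}\label{rankone}
Let $X$ have Picard rank one. Then no autoequivalence has entropy in $(0,c)$. The entropy of $\Phi$ is zero if and only if a power of $\Phi$ is, up to shift, a power of a spherical twist or the tensor product with a line bundle on a twisted Fourier--Mukai partner.
\end{coro}

\begin{proof}
The listed functors have entropy zero, since $I(G,\Phi^nG)$ grows polynomially. Conversely let $h(\Phi)<c$. In case (a) the configuration has at most one object.

In case (b), every $\Phi^k\mc O_x$ is orthogonal to general skyscraper sheaves, so its cohomology sheaves are torsion. In Picard rank one, a nonzero torsion sheaf has $\dim\Hom^1\ge2$ with itself, with equality only for a skyscraper sheaf. The $\Hom^1$ terms survive as in Lemma~\ref{layers}(a), so $\Phi^k\mc O_x$ is a shifted skyscraper sheaf. Thus $\Phi^k$ is composed of an automorphism of $X'$, a line bundle and a shift. The group $\Aut X'$ is finite.
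\end{proof}

\section{Open questions}

\subsection{Reducible autoequivalences}

The alternative (a) leads to braid groups of ADE type. The alternative (b) involves twists along $(-2)$-curves. Both contain elements of positive entropy, and our argument stops there.

\begin{q}
Is there a Nielsen--Thurston classification for the action of an ADE braid group on its Calabi--Yau category? Is the set of all entropies on a K3 surface discrete?
\end{q}

\subsection{Pseudo-Anosov autoequivalences}

A pseudo-Anosov map stretches all curves at the same rate. This is the property taken as a definition in \cite{FFHKL}.

\begin{q}
For which irreducible autoequivalences do all nonzero objects grow at the rate $e^{h(\Phi)}$? Are there finitely many conjugacy classes, modulo shifts, of irreducible autoequivalences of bounded entropy?
\end{q}

\subsection{The size of the gap}

We made no attempt to estimate $c$. For automorphisms of surfaces, the least positive entropy is the logarithm of Lehmer's number \cite{Mc}.

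\begin{q}
What is the best constant $c$ in Theorem~\ref{main}?
\end{q}

\end{document}
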